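\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\CC}{\mathbb C}\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\gA}{\mathfrak A}\newcommand{\gN}{\mathfrak N}
\newcommand{\gT}{\mathfrak T}
\newcommand{\lam}{\lambda}
\newcommand{\rng}{\operatorname{rng}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The similarity problem]{On the similarity problem associated with $J$-contractive and generalized $J$-inner matrix functions}
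\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An invertible Hilbert space operator $T$ with $I-T^*T$ of finite rank has a $J$-contractive characteristic mvf (matrix valued function) $W$. It is shown that $T$ is similar to a unitary operator if and only if $W^{\pm1}$ are holomorphic in the disc, the eigenvalues of $JW^*JW$ stay away from $0$ and $\infty$, and the forms $J-W^*JW$ and $J-WJW^*$ are comparable with harmonic mvf's. This extends the Sz.-Nagy--Foias criterion from contractions to arbitrary signature. A corresponding criterion is obtained in Pontryagin spaces, and thus for generalized $J$-inner mvf's. For triangular operators the method yields the two weight theorem for the Hilbert transform with matrix measures: boundedness is equivalent to the Poisson $A_2$ condition together with testing on arcs.
\end{abstract}

\maketitle

\section{Introduction}

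Let $J=J^*=J^{-1}$ be an $m\times m$ matrix, let $\DD$ be the open unit disc with boundary $\TT$, and let $\cX$ be a Pontryagin space of negative index $\kappa\ge0$. A bounded operator ${\bf M}$ in $\cX\oplus\CC^m$ is called a {\it $J$-unitary node} if
\begin{equation}\label{node}
{\bf M}=\begin{bmatrix}T&F\\G&D\end{bmatrix},\qquad
{\bf M}^{[*]}(I\oplus J){\bf M}={\bf M}(I\oplus J){\bf M}^{[*]}=I\oplus J .
\end{equation}
Here $[*]$ refers to the inner product of $\cX$ and the standard inner product of $\CC^m$. We write $*$ for Hilbert space adjoints. The {\it characteristic function} of the node is the mvf (matrix valued function)
\[
W(\lam)=D+\lam G(I-\lam T)^{-1}F .
\]
Every invertible $T$ for which $I-T^{[*]}T$ has finite rank occurs in such a node. If $\kappa=0$, then $W$ is $J$-contractive. The generalized $J$-inner mvf's $W\in\cU_\kappa(J)$ studied by Derkach and Dym \cite{DD} are characteristic functions whenever they are holomorphic at $0$. For these, $T$ is the backward shift in the Pontryagin space $\cK(W)$ with reproducing kernel
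\[
{\mathsf K}^W_\omega(\lam)=\frac{J-W(\lam)JW(\omega)^*}{1-\lam\bar\omega};
\]
see \cite{AD86} and \cite{ADRS}.

We write $\rng A$ and $\sigma(A)$ for the range and the spectrum of $A$, and
\[
W^\sim(\lam)=W(\bar\lam)^*,\qquad
P(\lam,\zeta)=\frac{1-|\lam|^2}{|\zeta-\lam|^2}.
\]
Normalized arc length on $\TT$ is denoted by $\ell$. Two nonnegative mvf's are {\it comparable}, $A\asymp B$, if $C^{-1}A\le B\le CA$ for a constant $C$. The symbol $c_d$ stands for constants that depend only on $d$.

This paper is concerned with the problem of deciding from $W$ whether $T$ is similar to a unitary operator. For contractions ($\kappa=0$, $J=I_m$) this is so exactly when $W^{-1}$ is bounded in $\DD$, by a theorem of Sz.-Nagy and Foias \cite[Chapter IX]{SNF}; see also \cite{GK}. For indefinite $J$, boundedness of $W^{\pm1}$ is sufficient (\cite{Sakh}, \cite{DF}) but not necessary. The criteria of van Casteren \cite{vC}, Naboko \cite{Nab} and Malamud \cite{Mal} are necessary and sufficient, but they require integral estimates of the resolvent on every vector of the space. Nikolski and Treil \cite{NT} showed that the pointwise estimate
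\begin{equation}\label{LRG}
\|(T-\mu)^{-1}\|\le C\,\big|1-|\mu|\big|^{-1},\qquad |\mu|\ne1,
\end{equation}
is not sufficient even for rank one perturbations of unitary operators. They traced the difficulty to the two weight problem for the Hilbert transform. For some classes of indefinite Sturm--Liouville operators there are criteria in terms of Weyl functions; see \cite{Kos} and \cite{CDT}.

Three results are proved here:
\begin{enumerate}
\item[(1)] A criterion in terms of $W$ alone, for $\kappa=0$ and every $J$.
\item[(2)] Its counterpart for $\kappa>0$.
\item[(3)] A solution of the two weight problem for the Hilbert transform with matrix measures.
\end{enumerate}

To state the first, put
\[
\Phi=J-W^*JW,\qquad \Psi=J-WJW^*,\qquad N=JW^*JW,
\]
and consider the condition
\begin{equation}\label{R}
W\text{ is holomorphic and invertible in }\DD,\qquad
\sup_{\DD}\tr(N+N^{-1})<\infty .
\end{equation}
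For $\kappa=0$ and invertible $W(\lam)$ the eigenvalues of $N(\lam)$ are positive.

\begin{thm}\label{thm:1}
Let $W$ be the characteristic function of a $J$-unitary node \eqref{node} with $\kappa=0$. Then the following statements are equivalent:
\begin{enumerate}
\item[\rm(1)] $T$ is similar to a unitary operator.
\item[\rm(2)] Condition \eqref{R} holds, and each of $\Phi$ and $\Psi$ is comparable in $\DD$ with a harmonic mvf.
\item[\rm(3)] Condition \eqref{R} holds, and there is a constant $C$ such that, for $\Theta=\Phi$ and for $\Theta=\Psi$,
\[
\limsup_{r\uparrow1}\int_\TT P(\lam,\zeta)\,e^*\Theta(r\zeta)e\,d\ell(\zeta)\le C\,e^*\Theta(\lam)e
\qquad(\lam\in\DD,\ e\in\CC^m).
\]
\item[\rm(4)] $\sigma(T)\subseteq\TT$, and there is a constant $C$ such that
\[
\|T^nk\|+\|(T^*)^{-n}k\|\le C\|k\|
\]
for all $n\ge0$ and all $k=(T-\mu)^{-1}Fe$ with $|\mu|\ne1$, $e\in\CC^m$.
\end{enumerate}
\end{thm}

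If $J=I_m$, then \eqref{R} is the Sz.-Nagy--Foias condition. In general neither half of (2) implies the other; see Remark~\ref{rem:indep}.

If $\kappa>0$, then $\Phi$ and $\Psi$ need not be nonnegative, and they have to be replaced by majorants. Suppose that $\sigma(T)\subseteq\TT$, so that $W$ and the space $\cK(W)$ are defined on $\CC\setminus\TT$. Define the mvf $\widehat\Psi_W$ by
\[
e^*\widehat\Psi_W(\mu)e=\big|1-|\mu|^2\big|\;\|{\mathsf K}^W_\mu e\|^2,\qquad|\mu|\ne1,
\]
where the norm comes from a fundamental decomposition of $\cK(W)$. Different decompositions give comparable mvf's. For generalized $J$-inner $W$, a decomposition is constructed in \cite[Section 4.5]{DD} from a Kre\u{\i}n--Langer factorization. The node is {\it closely connected} if the ranges of $T^nF$ and $(T^{[*]})^nG^{[*]}$, $n\ge0$, span a dense subspace of $\cX$.

\begin{thm}\label{thm:2}
Let $W$ be the characteristic function of a closely connected $J$-unitary node with $\kappa\ge0$ and $\sigma(T)\subseteq\TT$. Then $T$ is similar to a unitary operator in a Hilbert space if and only if, for $Y=W$ and for $Y=W^\sim$, there is a harmonic mvf $V_Y$ in $\DD$ such that
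\[
\widehat\Psi_Y(\lam)\asymp V_Y(\lam)\asymp\widehat\Psi_Y(1/\bar\lam),\qquad 0<|\lam|<1 .
\]
\end{thm}

For the third result, let $\sigma_1$ and $\sigma_2$ be finite nonnegative $d\times d$ matrix measures on $\TT$, with Poisson integrals $P[\sigma_j]$. The Hilbert transform is taken in its Cauchy form and regularized in the sense of Abel:
\[
C_r:L_2(\sigma_1)\to L_2(\sigma_2),\qquad
(C_rf)(\xi)=\int_\TT\frac{d\sigma_1(\zeta)f(\zeta)}{1-r\xi\bar\zeta},\qquad0<r<1 .
\]
The adjoint $C_r^*$ is given by the same formula with the measures interchanged. Put
\[
\gN=\sup_r\|C_r\|,\qquad
\gA=\sup_{\lam\in\DD}\big\|P[\sigma_2](\lam)^{1/2}P[\sigma_1](\lam)^{1/2}\big\| .
\]
Let $\gT$ be the least constant such that
\[
\|1_IC_r(1_Ie)\|_{\sigma_2}\le\gT\|1_Ie\|_{\sigma_1},\qquad
\|1_IC_r^*(1_Ie)\|_{\sigma_1}\le\gT\|1_Ie\|_{\sigma_2}
\]
for all $r$, all $e\in\CC^d$ and all arcs $I$, including $I=\TT$.

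\begin{thm}\label{thm:3}
For every pair of finite nonnegative $d\times d$ matrix measures on $\TT$,
\[
\tfrac13(\gA+\gT)\le\gN\le c_d(\gA+\gT).
\]
\end{thm}

For $d=1$ this is, apart from the choice of regularization, the conjecture of Nazarov, Treil and Volberg \cite{Vol}, which was proved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{Lac}. That theorem is not used below, so the argument also gives a short proof of it. Hyt\"onen's variant \cite{Hyt}, in which the interaction of a common atom with itself is omitted, is not treated here. For $d>1$ the closest results known to me are the theorem of Treil and Volberg \cite{TV} for a matrix weight and its inverse, and the two weight theorem for well localized dyadic operators in \cite{BCTW}.

All three theorems rest on a square function estimate for oblique Poisson averages, Lemma~\ref{lem:SF}. These averages are analogs of the adapted martingales of \cite{CJS}. The estimate is proved by introducing a parameter and recovering the required quantity from a polynomial of bounded degree. This device is adapted from the ``Bellman function with a parameter'' of \cite{NPTV} and \cite{CT}. The construction of invariant norms by averaging powers goes back to Sz.-Nagy \cite{SN} and also underlies \cite{vC}, \cite{Nab} and \cite{Mal}.

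Section~\ref{S2} relates the forms $\Phi$ and $\Psi$ to averages of the powers of $T$ and records an energy identity. Section~\ref{S3} contains the square function estimate and the proofs of Theorems~\ref{thm:1} and~\ref{thm:2}. Section~\ref{S4} gives a boundedness test for solutions of Stein equations and derives Theorem~\ref{thm:3} from it.

\section{Preliminaries}\label{S2}

\subsection{Tame pairs}
Let $A$ be a bounded operator in a Hilbert space $\cH$ with $\sigma(A)\subseteq\TT$, let $B:\CC^m\to\cH$, and let $\cN=\rng B$. The {\it interior} and {\it exterior forms} of the pair $(A,B)$ are defined for $\lam\in\DD$ by
\[
\begin{split}
e^*\Phi_{A,B}(\lam)e&=(1-|\lam|^2)\|(I-\lam A)^{-1}Be\|^2,\\
e^*\Phi^\circ_{A,B}(\lam)e&=(1-|\lam|^2)\|(A-\bar\lam)^{-1}Be\|^2 .
\end{split}
\]
Put $\cK_\mu=(A-\mu)^{-1}\cN$ for $|\mu|\ne1$, and $\cK_\infty=\cN$. For $f\in\cH$ let
\[
p_r(f)^2=(1-r^2)\sum_{n\ge0}r^{2n}\|A^nf\|^2=(1-r^2)\int_\TT\|(I-r\zeta A)^{-1}f\|^2d\ell(\zeta),
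\]
and let $\bar p(f)=\limsup_{r\uparrow1}p_r(f)$. Then $\bar p$ is a seminorm with values in $[0,\infty]$, and
\begin{equation}\label{pr}
r^2p_r(Af)^2=p_r(f)^2-(1-r^2)\|f\|^2,\qquad p_r(Rf)\le\|R\|\,p_r(f)
\end{equation}
for every bounded $R$ that commutes with $A$.

\begin{definition}
The pair $(A,\cN)$ is {\it tame}, with constant $Q$, if $\bar p(k)\le Q\|k\|$ for all $k\in\cK_\mu$ and all $\mu\in(\CC\cup\{\infty\})\setminus\TT$.
\end{definition}

\begin{lem}\label{lem:tame}
In this setting:
\begin{enumerate}
\item[\rm(1)] $(A,\cN)$ is tame with constant $Q$ if and only if, for all $\lam\in\DD$ and $e\in\CC^m$,
\begin{equation}\label{tame}
\begin{split}
\limsup_{r\uparrow1}\int_\TT P(\lam,\zeta)\,&e^*\Phi_{A,B}(r\zeta)e\,d\ell(\zeta)\\
&\le Q^2\min\{e^*\Phi_{A,B}(\lam)e,\ e^*\Phi^\circ_{A,B}(\lam)e\}.
\end{split}
\end{equation}
\item[\rm(2)] If $\Phi_{A,B}\asymp V\asymp\Phi^\circ_{A,B}$ for a harmonic mvf $V$, then $(A,\cN)$ is tame.
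\item[\rm(3)] If $A$ is similar to a unitary operator, then such an mvf $V$ exists.
\item[\rm(4)] If $(A,\cN)$ is tame, then so is $(A,\cN')$ for every finite dimensional subspace $\cN'$ of the linear span of the spaces $A^n\cN$, $n\in\ZZ$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $k=(I-\lam A)^{-1}Be$, $k^\circ=(A-\bar\lam)^{-1}Be$ and $a=r\zeta$ with $r>|\lam|$. Then
\[
\begin{split}
(I-aA)^{-1}k&=\frac{a(I-aA)^{-1}Be-\lam k}{a-\lam},\\
(I-aA)^{-1}k^\circ&=\frac{a(I-aA)^{-1}Be+k^\circ}{1-a\bar\lam}.
\end{split}
\]
The second terms in the numerators contribute $o(1)$ to $p_r$. Hence both $(1-|\lam|^2)\bar p(k)^2$ and $(1-|\lam|^2)\bar p(k^\circ)^2$ are equal to the left hand side of \eqref{tame}.

(2) This follows from (1), since $\int P(\lam,\zeta)V(r\zeta)\,d\ell(\zeta)=V(r\lam)$.

(3) Let $A=Z^{-1}UZ$ with $U$ unitary. Since $|1-\lam\zeta|=|\zeta-\bar\lam|$ on $\TT$, the two forms of $(U,ZB)$ coincide. They are harmonic, and they are comparable with the forms of $(A,B)$.

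(4) By \eqref{pr}, tameness passes from $\cN$ to $A^{-1}\cN$, and it clearly passes to subspaces. It therefore suffices to treat $\cN'=\cN+A\cN$. The seminorm $\bar p$ is finite, and hence bounded, on $\cN'$. For $|\mu|\ge2$ the required estimate follows from \eqref{pr}, because $\|A-\mu\|\,\|(A-\mu)^{-1}\|$ is bounded there.

Let $|\mu|\le2$, and let $\mathcal E$ be a complement of $\cN\cap A^{-1}\cN$ in $\cN$. Since $\cN\cap A^{-1}\cN\subseteq\cK_\mu$,
\[
(A-\mu)^{-1}\cN'=\cK_\mu+\cN=\cK_\mu+\mathcal E .
\]
If $x=k+n$ with $k\in\cK_\mu$ and $n\in\mathcal E$, then $(A-\mu)x-An\in\cN$. Therefore
\[
\|n\|\le C\operatorname{dist}(An,\cN)\le C(\|A\|+2)\|x\|,
\]
with $C$ independent of $\mu$. Thus $\bar p(x)\le Q\|k\|+\bar p(n)\le C'\|x\|$.
\end{proof}

\subsection{The forms of a node}
The relations \eqref{node} include
\begin{equation}\label{rel}
\begin{aligned}
TT^{[*]}+FJF^{[*]}&=I,&\qquad TG^{[*]}+FJD^*&=0,\\
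T^{[*]}T+G^{[*]}JG&=I,& T^{[*]}F+G^{[*]}JD&=0,
\end{aligned}
\end{equation}
and they lead to the standard identities
\begin{equation}\label{kern}
\begin{split}
{\mathsf K}^W_\omega(\lam)&=G(I-\lam T)^{-1}(I-\bar\omega T^{[*]})^{-1}G^{[*]},\\
{\mathsf K}^{W^\sim}_\omega(\lam)&=F^{[*]}(I-\lam T^{[*]})^{-1}(I-\bar\omega T)^{-1}F .
\end{split}
\end{equation}
The adjoint ${\bf M}^{[*]}$ is a node with characteristic function $W^\sim$.

\begin{lem}\label{lem:spec}
If $I-\lam T$ is invertible, then $W(\lam)$ is invertible if and only if $T^{[*]}-\lam$ is invertible. If $\kappa=0$, then $\sigma(T)\subseteq\TT$ if and only if $W$ is holomorphic and invertible in $\DD$.
\end{lem}

\begin{proof}
The first assertion follows by taking a Schur complement in
\[
{\bf M}^{-1}\begin{bmatrix}I-\lam T&F\\-\lam G&D\end{bmatrix}
=\begin{bmatrix}T^{[*]}-\lam&0\\JF^{[*]}&I_m\end{bmatrix}.
\]
For the second it remains to show that, if $\kappa=0$, $\mu\in\sigma(T)$ and $|\mu|>1$, then $1/\mu$ is a pole of $W$. The essential norm of $T$ is at most $1$, so $\mu$ is an isolated eigenvalue whose Riesz projection $E$ has finite rank. By \eqref{rel}, $G$ is injective on $\ker(T-\mu)$ and $F^*$ is injective on $\ker(T^*-\bar\mu)$. Hence the realization $\lam GE(I-\lam T)^{-1}EF$ on $\rng E$ is observable and controllable, and so it has a pole at $1/\mu$. The remaining part of $W$ is holomorphic at that point.
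\end{proof}

Suppose that $\sigma(T)\subseteq\TT$, and put
\[
T_\sharp=(T^{[*]})^{-1},\qquad F_\sharp=T_\sharp G^{[*]} .
\]
Then $D$ is invertible and $F_\sharp=-FD^{-1}J$, so that $\rng F_\sharp=\rng F$. Moreover,
\begin{equation}\label{swap}
\begin{split}
(I-\lam T_\sharp)^{-1}F_\sharp&=(T^{[*]}-\lam)^{-1}G^{[*]},\\
(T_\sharp-\bar\lam)^{-1}F_\sharp&=(I-\bar\lam T^{[*]})^{-1}G^{[*]} .
\end{split}
\end{equation}

\begin{lem}\label{lem:forms}
Let $\kappa=0$ and $\sigma(T)\subseteq\TT$. Then $\Phi_{T,F}=\Phi$ and $\Phi^\circ_{T_\sharp,F_\sharp}=\Psi$. Each of the relations
\[
\Phi_{T,F}\asymp\Phi^\circ_{T,F},\qquad
\Phi_{T_\sharp,F_\sharp}\asymp\Phi^\circ_{T_\sharp,F_\sharp}
\]
is equivalent to \eqref{R}.
\end{lem}

\begin{proof}
The two equalities follow from \eqref{kern} and \eqref{swap}. By \eqref{rel},
\[
(T-\bar\lam)(I-\bar\lam T^*)^{-1}G^*=-FJW(\lam)^* .
\]
Therefore
\[
\Phi^\circ_{T,F}=JW^{-1}\Psi W^{-*}J=J(N^{-1}-I_m),\qquad
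\Phi_{T,F}=J(I_m-N)=\Phi^\circ_{T,F}N .
\]
Both forms have kernel $\ker F$, and $N$ is the identity on this subspace. The eigenvalues of $N$ on $\CC^m/\ker F$ are the eigenvalues of the positive definite form $\Phi_{T,F}$ relative to $\Phi^\circ_{T,F}$. This proves the first equivalence. The second follows by applying the first to ${\bf M}^*$ and using \eqref{swap}, since $JWJW^*$ and $N$ have the same eigenvalues.
\end{proof}

\subsection{An energy identity}
For an operator $A$ with $\sigma(A)\subseteq\TT$ and $\lam\in\DD$ put
\begin{equation}\label{Pois}
\begin{split}
P_\lam(A)&=(1-|\lam|^2)(I-\bar\lam A^{-1})^{-1}(I-\lam A)^{-1}\\
&=(1-|\lam|^2)(A^{-1}-\lam)^{-1}(A-\bar\lam)^{-1}.
\end{split}
\end{equation}
This function is harmonic, as it equals $(I-\lam A)^{-1}+(I-\bar\lam A^{-1})^{-1}-I$. If $A$ is unitary, its values are positive and invertible. With $\lam=x+iy$, we use the notation
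\[
d\nu=\frac2\pi\log\frac1{|\lam|}\,dx\,dy,\qquad
\nabla v=(\partial v,\bar\partial v),\qquad
|(a,b)|_V^2=a^*Va+b^*Vb .
\]
Matrices act on pairs $(a,b)$ componentwise.

\begin{lem}\label{lem:energy}
Let $U$ be unitary in $\cH$, let $B:\CC^d\to\cH$ be injective and let $h\in\cH$. Put
\[
V=B^*P_\lam(U)B,\qquad v=V^{-1}B^*P_\lam(U)h,
\]
\[
R(\lam)=\min_{e\in\CC^d}\langle P_\lam(U)(h-Be),h-Be\rangle .
\]
Then
\[
\int_\DD|\nabla v|_V^2\,d\nu=R(0)-\lim_{r\uparrow1}\int_\TT R(r\zeta)\,d\ell(\zeta)\le\|h\|^2 .
\]
\end{lem}

\begin{proof}
The minimum is attained at $e=v$, and $R=\langle P_\lam(U)h,h\rangle-\alpha^*V^{-1}\alpha$, where $\alpha=Vv$. If a dot denotes differentiation in $x$ or in $y$, then the corresponding second derivative of $\alpha^*V^{-1}\alpha$ is
\[
2\dot v^*V\dot v+2\operatorname{Re}v^*\ddot\alpha-v^*\ddot Vv .
\]
Since $\alpha$ and $V$ are harmonic, it follows that $\partial\bar\partial R=-|\nabla v|^2_V$. Now apply Green's formula in the disc $|\lam|<r$ and let $r\uparrow1$. The inequality holds because $R\ge0$ and $R(0)\le\|h\|^2$.
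\end{proof}

\section{Oblique averages and the basic theorem}\label{S3}

\subsection{The square function estimate}
The function $v$ of Lemma~\ref{lem:energy} is obtained by orthogonal projection. The next lemma shows that the estimate persists for uniformly bounded oblique projections.

\begin{lem}\label{lem:SF}
Let $U$ be unitary in $\cH$, let $B_1,B_2:\CC^d\to\cH$ be injective, and put
\[
V_j=B_j^*P_\lam(U)B_j,\qquad M=B_2^*P_\lam(U)B_1 .
\]
Suppose that $M$ is invertible and $\|V_1^{1/2}M^{-1}V_2^{1/2}\|\le L$ throughout $\DD$. Then, for every $h\in\cH$, the function $w=M^{-1}B_2^*P_\lam(U)h$ satisfies
\[
\Big(\int_\DD|M\nabla w|^2_{V_2^{-1}}\,d\nu\Big)^{1/2}\le c_dL^{2d}\|h\| .
\]
\end{lem}

\begin{proof}
The matrix $V_2^{-1/2}MV_1^{-1/2}$ is a contraction whose inverse has norm at most $L$. Thus $L\ge1$, and the eigenvalues of
\[
\Gamma=V_1^{-1}M^*V_2^{-1}M
\]
lie in $[L^{-2},1]$. Put $Y=V_2^{-1}M$ and $v_j=V_j^{-1}B_j^*P_\lam(U)h$. Then $Yw=v_2$, and so
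\[
|M\nabla w|_{V_2^{-1}}=|Y\nabla w|_{V_2}=|\nabla v_2-(\nabla Y)w|_{V_2}.
\]
Lemma~\ref{lem:energy} controls the term $\nabla v_2$. It remains to estimate $[w]$, where
\[
[e]=\Big(\int_\DD|(\nabla Y)e|^2_{V_2}\,d\nu\Big)^{1/2}\qquad\text{for } e:\DD\to\CC^d .
\]
This seminorm involves no derivatives of $e$. Hence $[\gamma e]\le\sup|\gamma|\cdot[e]$ for scalar functions $\gamma$.

Let $s,t\ge1$. Apply Lemma~\ref{lem:energy} to the operator $U\oplus U\oplus U$, the vector $(h,0,0)$ and the map
\[
(e_1,e_2)\mapsto(B_1e_1+B_2e_2,\ \sqrt s\,B_1e_1,\ \sqrt t\,B_2e_2).
\]
The minimizer $(e_1(\lam),e_2(\lam))$ is the solution of
\begin{equation}\label{normal}
(1+s)e_1+V_1^{-1}M^*e_2=v_1,\qquad Ye_1+(1+t)e_2=v_2 .
\end{equation}
The Gram matrix of this map dominates $\operatorname{diag}(sV_1,tV_2)$. Therefore
\[
\int_\DD\big(|\nabla e_1|_{V_1}^2+|\nabla e_2|_{V_2}^2\big)\,d\nu\le\|h\|^2 .
\]
Differentiation of the second equation in \eqref{normal} gives
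\[
(\nabla Y)e_1=\nabla v_2-Y\nabla e_1-(1+t)\nabla e_2 .
\]
Since $Y^*V_2Y\le V_1$, it follows that $[e_1]\le(3+t)\|h\|$.

On the other hand, $e_2=Y(w-e_1)/(1+t)$. Substitution in the first equation in \eqref{normal} yields
\[
e_1=(\rho-\Gamma)^{-1}\big((1+t)v_1-\Gamma w\big),\qquad\rho=(1+s)(1+t).
\]
Every $\rho\ge6$ is attained both with $t=1$ and with $t=2$. Twice the solution $e_1$ for $t=2$, minus three times the solution for $t=1$, is equal to $(\rho-\Gamma)^{-1}\Gamma w$. Thus
\begin{equation}\label{rho}
[(\rho-\Gamma)^{-1}\Gamma w]\le22\|h\|\qquad\text{for }\rho\ge6 .
\end{equation}

For fixed $\lam$, the matrix $\det(\rho-\Gamma)(\rho-\Gamma)^{-1}$ is a polynomial in $\rho$ of degree $d-1$. Its value at $\rho=0$ is a linear combination of its values at $\rho_j=5+j$, $j=1,\dots,d$, with coefficients $l_j$ that depend only on $d$. Consequently,
\[
w=\sum_{j=1}^d\gamma_j\,(\rho_j-\Gamma)^{-1}\Gamma w,\qquad
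\gamma_j=-l_j\,\frac{\det(\rho_j-\Gamma)}{\det(-\Gamma)} .
\]
Since $|\gamma_j|\le c_dL^{2d}$, the bound \eqref{rho} gives $[w]\le c_dL^{2d}\|h\|$.
\end{proof}

\subsection{The basic theorem}
Let $\cN$ be a subspace of dimension $d$, $0<d<\infty$, in a Hilbert space $\cH$, with orthogonal projection $\Pi$. Suppose that
\begin{equation}\label{setting}
T=SU,\qquad U\text{ is unitary},\qquad S-I=\Pi(S-I)\Pi,\qquad\sigma(T)\subseteq\TT .
\end{equation}
Then $T_*:=(T^*)^{-1}=S^{-*}U$ satisfies the same assumptions. The differences of $U$, $T$ and $T_*$ have their ranges in $\cN$. Hence the spaces
\[
\cK_\mu=\{x:\,(A-\mu)x\in\cN\}
\]
are the same for $A=U$, $A=T$ and $A=T_*$. By the resolvent identity, so is the space
\[
\cD=\operatorname{span}\{\varphi(A)n:\ n\in\cN,\ \varphi\text{ rational with no poles on }\TT\}.
\]
A seminorm is called {\it Hilbertian} if it comes from a nonnegative sesquilinear form.

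\begin{proposition}\label{prop:core}
Assume \eqref{setting}. Let $p$ and $q$ be Hilbertian seminorms on $\cD$ such that:
\begin{enumerate}
\item[\rm(i)] $p(Tf)=p(f)$, $q(T_*g)=q(g)$ and $|\langle f,g\rangle|\le p(f)q(g)$ for $f,g\in\cD$;
\item[\rm(ii)] $p(k)\le Q\|k\|$ and $q(k)\le Q\|k\|$ for all $k\in\cK_\mu$ and all $\mu\in(\CC\cup\{\infty\})\setminus\TT$.
\end{enumerate}
Then $\|f\|\le c_dQ^{4d+1}p(f)$ for every $f\in\cD$.
\end{proposition}

\begin{proof}
Identify $\cN$ with $\CC^d$ and fix $f\in\cD$. The assumptions imply that $Q\ge1$.

{\it Step 1: the norm of $f$ in terms of $U$.} Let $u(\lam)\in\cN$ be defined by
\[
\Pi P_\lam(U)(f-u)=0 .
\]
This is the function $v$ of Lemma~\ref{lem:energy} for the inclusion of $\cN$ in $\cH$. Write $f=\sum\varphi_j(U)n_j$, and use $\sum\varphi_j(1/\lam)n_j$ as a competitor in the minimum that defines $R(\lam)$. The functions $(\varphi_j(\zeta)-\varphi_j(1/\lam))/(1-\lam\zeta)$ are uniformly bounded on $\TT$ for $|\lam|$ close to $1$. Hence $R(\lam)=O(1-|\lam|^2)$, and Lemma~\ref{lem:energy} gives
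\begin{equation}\label{normU}
\begin{split}
\|f\|^2=\|\Pi f\|^2+\int_\DD(1-|\lam|^2)\big(&\|(U-\bar\lam)^{-1}\partial u\|^2\\
&+\|(I-\lam U)^{-1}\bar\partial u\|^2\big)\,d\nu .
\end{split}
\end{equation}

{\it Step 2: passage from $U$ to $T$.} The vector $y=(1-|\lam|^2)^{-1}P_\lam(U)(f-u)$ is orthogonal to $\cN$. Therefore $T^{-1}y=U^*y$. Put $w=u+\lam(T-U)y\in\cN$. Then
\[
f-u=(I-\lam U)(I-\bar\lam U^*)y,\qquad
f-w=(I-\lam T)(I-\bar\lam T^{-1})y .
\]
It follows that
\begin{equation}\label{w}
\Pi P_\lam(T)(f-w)=0
\end{equation}
and that
\[
\begin{split}
(I-\lam T)^{-1}(f-w)&=(I-\bar\lam U^*)y=(I-\lam U)^{-1}(f-u),\\
(T-\bar\lam)^{-1}(f-w)&=(U^*-\lam)y=(U-\bar\lam)^{-1}(f-u).
\end{split}
\]
Apply $\bar\partial$ to the first of these two lines and $\partial$ to the second. In each case the derivative of the resolvent vanishes. Thus \eqref{normU} becomes
\begin{equation}\label{normT}
\|f\|^2=\|\Pi f\|^2+\int_\DD\big(\|K^\circ\partial w\|^2+\|K\bar\partial w\|^2\big)\,d\nu,
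\end{equation}
where
\[
K=\sqrt{1-|\lam|^2}\,(I-\lam T)^{-1}|_\cN,\qquad
K^\circ=\sqrt{1-|\lam|^2}\,(T-\bar\lam)^{-1}|_\cN .
\]
Define $K_*$ and $K_*^\circ$ in the same way with $T_*$ in place of $T$. Then $K$ and $K_*$ map $\cN$ bijectively onto $\cK_{1/\lam}$, while $K^\circ$ and $K_*^\circ$ map $\cN$ bijectively onto $\cK_{\bar\lam}$. By \eqref{Pois},
\begin{equation}\label{M}
M:=\Pi P_\lam(T)|_\cN=(K_*)^*K=(K^\circ_*)^*K^\circ .
\end{equation}
Hence $M$ is invertible, and $KM^{-1}(K_*)^*$ is the orthogonal projection onto $\cK_{1/\lam}$.

{\it Step 3: the estimate.} By (i), $p$ is a norm. Let $\cH_p$ be the completion of $\cD$ in this norm. Then $T$ extends to a unitary operator $U_p$ in $\cH_p$. Also by (i), there is an injective linear map $\iota:\cD\to\cH_p$ such that
\[
\langle x,\iota g\rangle_p=\langle x,g\rangle,\qquad p(\iota g)\le q(g),\qquad\iota T_*g=U_p\iota g\qquad(x,g\in\cD).
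\]
We apply Lemma~\ref{lem:SF} to $U_p$ and $h=f$, with $B_1$ the inclusion of $\cN$ in $\cH_p$ and $B_2=\iota|_\cN$. Since $B_2^*P_\lam(U_p)x=\Pi P_\lam(T)x$ for $x\in\cD$, the functions $M$ and $w$ of that lemma are those in \eqref{M} and \eqref{w}. Assumption (ii) gives
\begin{equation}\label{V}
V_1\le Q^2K^*K,\qquad V_2\le Q^2(K_*)^*K_*,\qquad V_2\le Q^2(K_*^\circ)^*K_*^\circ .
\end{equation}
The first two inequalities imply that
\[
\|V_1^{1/2}M^{-1}V_2^{1/2}\|\le Q^2\|KM^{-1}(K_*)^*\|=Q^2 .
\]
So Lemma~\ref{lem:SF} is applicable with $L=Q^2$. Furthermore, for $a\in\cN$,
\[
\|Ka\|=\sup_{e\ne0}\frac{|\langle Ma,e\rangle|}{\|K_*e\|}\le Q\|V_2^{-1/2}Ma\| .
\]
The third inequality in \eqref{V} gives the same bound for $\|K^\circ a\|$. Therefore the integral in \eqref{normT} does not exceed
\[
Q^2\int_\DD|M\nabla w|^2_{V_2^{-1}}\,d\nu\le c_dQ^{8d+2}p(f)^2 .
\]
Finally, $\|\Pi f\|\le Qp(f)$ by (i) and (ii).
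\end{proof}

\begin{thm}\label{thm:basic}
Let $T$ be a bounded operator in a Hilbert space with $\sigma(T)\subseteq\TT$, and let $\cN$ be a finite dimensional subspace that contains $\rng(I-TT^*)$. If the pairs $(T,\cN)$ and $(T_*,\cN)$ are tame, then $T$ is similar to a unitary operator.
\end{thm}

\begin{proof}
We may assume that $\cN\ne\{0\}$. The polar decomposition $T=(TT^*)^{1/2}U$ satisfies \eqref{setting}. The closure of $\cD$ reduces $T$, and $T=U$ on its orthogonal complement. It is therefore enough to find a $T$-invariant Hilbertian norm on $\cD$ that is equivalent to the given one.

Let $p_r$ and $q_r$ be the averages of Subsection 2.1 for $T$ and $T_*$. By tameness and \eqref{pr}, they remain bounded on each vector of $\cD$ as $r\uparrow1$. Let $p$ and $q$ be their limits along an ultrafilter that tends to $1$. These are Hilbertian seminorms. They are invariant by \eqref{pr}, and they satisfy (ii) of Proposition~\ref{prop:core} by tameness. Since $\langle f,g\rangle=\langle T^nf,T_*^ng\rangle$ for every $n$, we also have $|\langle f,g\rangle|\le p_r(f)q_r(g)$. Thus (i) holds as well.

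Proposition~\ref{prop:core}, with the roles of $T$ and $T_*$ interchanged, gives $\|g\|\le Cq(g)$ on $\cD$. Let
\[
\widetilde p(f)=\sup\{|\langle f,g\rangle|:\ g\in\cD,\ q(g)\le1\}.
\]
This is a $T$-invariant Hilbertian seminorm with $\widetilde p(f)\le C\|f\|$ and $\widetilde p\le p$. Hence the pair $\widetilde p,q$ satisfies (i) and (ii) too. A second application of the proposition gives $\|f\|\le C\widetilde p(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
Let $\cN=\rng F=\rng F_\sharp$. This space contains $\rng(I-TT^*)$ by \eqref{rel}, and $T_\sharp=T_*$.

{\it Necessity.} Suppose that (1) holds. Then (4) is obvious. Lemma~\ref{lem:tame}(3), applied to $(T,F)$ and to $(T_\sharp,F_\sharp)$, together with Lemmas~\ref{lem:spec} and~\ref{lem:forms}, gives (2). The Poisson formula shows that (2) implies (3).

{\it Sufficiency.} Suppose that (3) holds. Then $\sigma(T)\subseteq\TT$ by Lemma~\ref{lem:spec}. By Lemma~\ref{lem:forms}, both forms of $(T,F)$ are comparable with $\Phi$, and both forms of $(T_\sharp,F_\sharp)$ are comparable with $\Psi$. Hence \eqref{tame} holds for both pairs, so $(T,\cN)$ and $(T_*,\cN)$ are tame.

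These pairs are also tame if (4) holds. Indeed, the spaces $\cK_\mu$ are the same for $T$ and $T_*$, and the inequality in (4) extends to $\cK_\infty$ by letting $\mu\to\infty$ with $n$ fixed. In either case Theorem~\ref{thm:basic} gives (1). \qed

\begin{remark}\label{rem:indep}
The scalar Schur function $W(\lam)=\frac12\exp\frac{\lam+1}{\lam-1}$ has $\Phi=\Psi\asymp1$, but it violates \eqref{R}. On the other hand, \eqref{LRG} implies that the operators $(T-\bar\lam)(I-\lam T)^{-1}$ and their inverses are uniformly bounded. By Lemma~\ref{lem:forms}, it therefore implies \eqref{R}. Thus the example in \cite{NT} satisfies \eqref{R}, and one of its forms $\Phi$, $\Psi$ is not comparable with a harmonic mvf.
\end{remark}

\subsection{Proof of Theorem \ref{thm:2}}
Let $\cN_0=\rng F$, and let $\cP$ be the linear span of the spaces $T^n\cN_0$, $n\in\ZZ$. By \eqref{rel}, $\rng(T_\sharp-T)\subseteq\cN_0$. Hence $\cP$ is also the span of the spaces $T_\sharp^n\cN_0$, that is, of the ranges of $(T^{[*]})^nG^{[*]}$, $n\in\ZZ$. Since the node is closely connected, $\cP$ is dense in $\cX$. By \eqref{kern}, the maps
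\[
(I-\bar\mu T)^{-1}Fe\mapsto{\mathsf K}_\mu^{W^\sim}e,\qquad
(I-\bar\mu T^{[*]})^{-1}G^{[*]}e\mapsto{\mathsf K}_\mu^{W}e\qquad(|\mu|\ne1)
\]
therefore extend to unitary maps of $\cX$ onto $\cK(W^\sim)$ and onto $\cK(W)$.

The dense subspace $\cP$ contains a negative subspace $\cX_-$ of dimension $\kappa$. Let $\mathcal J$ be the corresponding fundamental symmetry, and give $\cX$ the associated Hilbert norm. Then, in view of \eqref{swap},
\[
\begin{aligned}
\widehat\Psi_{W^\sim}(\lam)&\asymp\Phi_{T,F}(\bar\lam),&\qquad
\widehat\Psi_{W^\sim}(1/\bar\lam)&\asymp\Phi^\circ_{T,F}(\bar\lam),\\
\widehat\Psi_{W}(\lam)&\asymp\Phi^\circ_{T_\sharp,F_\sharp}(\lam),&
\widehat\Psi_{W}(1/\bar\lam)&\asymp\Phi_{T_\sharp,F_\sharp}(\lam).
\end{aligned}
\]
Moreover, $T_*=\mathcal JT_\sharp\mathcal J$.

{\it Necessity.} If $T$ is similar to a unitary operator, then so is $T_\sharp$, and Lemma~\ref{lem:tame}(3) applies to both.

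{\it Sufficiency.} By Lemma~\ref{lem:tame}(2), the pairs $(T,\cN_0)$ and $(T_\sharp,\cN_0)$ are tame. Let
\[
\cN=\cN_0+\cX_-+T\cX_-\subseteq\cP .
\]
By Lemma~\ref{lem:tame}(4), the pairs $(T,\cN)$ and $(T_\sharp,\cN)$ are tame. Since $\mathcal J$ is unitary and $\mathcal J\cN=\cN$, the pair $(T_*,\cN)$ is tame as well. Finally, $\rng(I-\mathcal J)=\cX_-$, and so \eqref{rel} shows that $I-TT^*=I-T\mathcal JT^{[*]}\mathcal J$ has its range in $\cN$. Theorem~\ref{thm:basic} completes the proof. \qed

\section{Stein equations and the two weight problem}\label{S4}

\subsection{Bounded solutions of a Stein equation}
For $j=1,2$ let $U_j$ be unitary in a Hilbert space $\cH_j$, and let $\cN_j\subseteq\cH_j$ be a subspace of dimension at most $d$. Define $\cK^j_\mu$ and $\cD_j$ from $(U_j,\cN_j)$ as in Section~\ref{S3}, and assume that $\cD_j$ is dense in $\cH_j$. Let $\Delta:\cH_1\to\cH_2$ vanish on $\cN_1^\perp$ and have its range in $\cN_2$.

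\begin{thm}\label{thm:stein}
Let $X:\cD_1\to\cH_2$ and $X':\cD_2\to\cH_1$ be linear maps such that $\langle Xf,g\rangle=\langle f,X'g\rangle$ for $f\in\cD_1$, $g\in\cD_2$, and
\begin{equation}\label{stein}
X-U_2XU_1^*=\Delta\qquad\text{on }\cD_1 .
\end{equation}
Suppose that $\|X|_{\cK_\mu^1}\|\le\tau$ and $\|X'|_{\cK_\mu^2}\|\le\tau$ for all $\mu\in(\CC\cup\{\infty\})\setminus\TT$. Then $\|X\|\le c_d\tau$.
\end{thm}

\begin{proof}
By scaling we may take $\tau=1$. In $\cH_2\oplus\cH_1$ put $U=U_2\oplus U_1$, $\cN=\cN_2\oplus\cN_1$ and
\[
T=\begin{bmatrix}I&-\Delta\\0&I\end{bmatrix}U,\qquad
Z=\begin{bmatrix}I&X\\0&I\end{bmatrix},\qquad
Z'=\begin{bmatrix}I&0\\-X'&I\end{bmatrix}.
\]
The operator $T$ is triangular with unitary diagonal entries, so \eqref{setting} holds. Here $\cD=\cD_2\oplus\cD_1$ and $\cK_\mu=\cK_\mu^2\oplus\cK_\mu^1$. By \eqref{stein} and its adjoint,
\[
ZTx=UZx,\qquad Z'T_*y=UZ'y,\qquad\langle Zx,Z'y\rangle=\langle x,y\rangle\qquad(x,y\in\cD).
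\]
Thus Proposition~\ref{prop:core} applies to $p(x)=\|Zx\|$ and $q(y)=\|Z'y\|$, with $Q=2$. It gives
\[
\|g\|\le c_d\big(\|g+Xf\|+\|f\|\big)\qquad(g\in\cD_2,\ f\in\cD_1).
\]
Now let $g$ tend to $-Xf$.
\end{proof}

\subsection{A Hardy inequality}
To pass from arcs to the spaces $\cK_\mu$ we need a matrix version of the weighted Hardy inequality. Its proof again uses the parameter device of \cite{CT}.

\begin{lem}\label{lem:hardy}
Let $E_k$, $k\in\ZZ$, be increasing orthogonal projections in $\cH_1$ that vanish for small $k$. Let $Q_k$ be decreasing orthogonal projections in $\cH_2$ that vanish for large $k$. If a bounded operator $R:\cH_1\to\cH_2$ has rank at most $d$, then
\[
\Big\|\sum_k(Q_k-Q_{k+1})RE_k\Big\|\le c_d\sup_k\|Q_kRE_k\| .
\]
\end{lem}

\begin{proof}
Let the supremum be at most $1$, and let $x\in\cH_1$ and $t\ge1$. The operator $G_k=E_kR^*Q_kRE_k$ has rank at most $d$, and $0\le G_k\le I$. The vector $u_k(t)=(I+tG_k)^{-1}E_kx$ minimizes
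\[
\|E_kx-u\|^2+t\|Q_kRu\|^2\qquad\text{over }u\in\rng E_k .
\]
Denote the minimum by $m_k$. Using $u_k(t)$ as a competitor at the next step, we get
\[
m_{k+1}\le m_k+\|(E_{k+1}-E_k)x\|^2-t\|(Q_k-Q_{k+1})Ru_k(t)\|^2 .
\]
Summation over $k$ gives
\[
\sum_k\|(Q_k-Q_{k+1})Ru_k(t)\|^2\le\|x\|^2 .
\]
The function $\det(I+tG_k)u_k(t)$ is a polynomial in $t$ of degree at most $d$. Hence
\[
E_kx=u_k(0)=\sum_{t=1}^{d+1}(-1)^{t-1}\binom{d+1}{t}\det(I+tG_k)\,u_k(t).
\]
The determinants in this sum are at most $(d+2)^d$, and the assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}
Let $U_j$ be multiplication by the independent variable in $\cH_j=L_2(\sigma_j)$, let $\cN_j$ consist of the constant functions, and let $\Delta f=\int d\sigma_1f\in\cN_2$. Then $\cD_j$ consists of the rational vector functions with no poles on $\TT$, and it is dense. Scalar functions will be identified with multiplication operators. For bounded scalar functions $a$ and $b$,
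\begin{equation}\label{aDb}
\|a\Delta b\|=\Big\|\Big(\int|a|^2d\sigma_2\Big)^{1/2}\Big(\int|b|^2d\sigma_1\Big)^{1/2}\Big\| ,
\end{equation}
and this quantity is monotone in $|a|$ and in $|b|$.

We have $C_r=\sum_{n\ge0}r^nU_2^n\Delta U_1^{-n}$. Therefore
\begin{equation}\label{Cr}
C_r-rU_2C_rU_1^*=\Delta,\qquad
C_r-U_2C_rU_1^*=\sum_{n\ge0}\beta_nU_2^n\Delta U_1^{-n},
\end{equation}
where $\beta_0=1$ and $\beta_n=-(1-r)r^{n-1}$ for $n\ge1$. Note that $\sum|\beta_n|=2$. If $X$ is a bounded solution of \eqref{stein}, then
\begin{equation}\label{CrX}
C_r=\sum_{n\ge0}\beta_nU_2^nXU_1^{-n},\qquad\text{and so}\qquad\gN\le2\|X\| .
\end{equation}
(For this way of handling regularizations, compare \cite{LT}.)

{\it Necessity.} Let $\gN<\infty$. Clearly $\gT\le\gN$. By \eqref{Cr}, a weak limit point $X$ of $C_r$ as $r\uparrow1$ satisfies \eqref{stein}. For $b(\zeta)=(\zeta-\lam)/(1-\bar\lam\zeta)$, equation \eqref{stein} gives
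\[
X-b(U_2)Xb(U_1)^*=(1-|\lam|^2)(I-\bar\lam U_2)^{-1}\Delta(I-\lam U_1^*)^{-1}.
\]
Hence $\gA\le2\gN$, by \eqref{aDb}.

{\it Sufficiency.} Let $\gA+\gT<\infty$. We write $\lesssim$ for inequalities that hold up to a factor $c_d$. For each arc $I$ there is a point $\lam\in\DD$ with $1_I\lesssim\ell(I)P(\lam,\cdot)$. Hence \eqref{aDb} and \eqref{Cr} give
\begin{equation}\label{comm}
\|1_I(U_2C_r-C_rU_1)1_I\|\le2\|1_I\Delta1_I\|\lesssim\ell(I)\,\gA .
\end{equation}
Fix $\mu\in\CC\setminus\TT$ and $e\in\CC^d$, and put $k(\zeta)=(\zeta-\mu)^{-1}$. The main task is to prove that
\begin{equation}\label{ktest}
\|C_r(ke)\|\lesssim(\gA+\gT)\|ke\| .
\end{equation}
Let $\chi_j$ be the indicator of the set $\{\zeta\in\TT:2^j\le|\zeta-\mu|<2^{j+1}\}$. Only finitely many of these sets are nonempty. Let $\zeta_0$ be a point of $\TT$ nearest to $\mu$.

{\it Step 1: distant blocks.} Suppose that $|\zeta-\mu|<t$ and $|\xi-\mu|\ge16t$ for some $\zeta,\xi\in\TT$. Then $|\zeta-\zeta_0|<2t$ and $|\xi-\zeta_0|\ge15t$; in particular $t<1$. Moreover, $|1-r\xi\bar\zeta_0|\ge|\xi-\zeta_0|/2$. Hence
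\[
\frac1{1-r\xi\bar\zeta}=\sum_{n\ge0}a_n(\xi)b_n(\zeta),\qquad
a_n=\frac{(r\xi)^n}{(1-r\xi\bar\zeta_0)^{n+1}},\quad b_n=(\bar\zeta-\bar\zeta_0)^n .
\]
For such $\xi$ and $\zeta$, and for $\lam=(1-t)\zeta_0$,
\[
|a_n(\xi)|^2\lesssim\Big(\frac2{15t}\Big)^{2n}\frac{P(\lam,\xi)}t,\qquad
|b_n(\zeta)|^2\lesssim(2t)^{2n}\,tP(\lam,\zeta).
\]
Put $E_l=\sum_{j\le l}\chi_j$ and $Q_l=\sum_{i\ge l+5}\chi_i$, and take $t=2^{l+1}$. Then \eqref{aDb} gives
\[
\|Q_l\,a_n\Delta b_n\,E_l\|\lesssim(4/15)^n\gA .
\]
Apply Lemma~\ref{lem:hardy} to $R=a_n\Delta b_n$ and sum over $n$. The same argument applies to $C_r^*$. We obtain
\begin{equation}\label{far}
\Big\|\sum_{i\ge j+5}\chi_iC_r\chi_j\Big\|+\Big\|\sum_{j\ge i+5}\chi_iC_r\chi_j\Big\|\lesssim\gA .
\end{equation}

{\it Step 2: neighboring blocks.} The set $I_i=\{\zeta\in\TT:|\zeta-\mu|<2^{i+5}\}$ is an arc, possibly empty, with $\ell(I_i)\lesssim2^i$. Put
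\[
\eta_i=\sum_{|j-i|\le4}\chi_j=1_{I_i}-1_{I_{i-9}} .
\]
Then $|k|\lesssim2^{-i}$ where $\eta_i\ne0$, and
\[
\chi_iC_r(k\eta_ie)=k\chi_iC_r(1_{I_i}e)-k\chi_iC_r(1_{I_{i-9}}e)+k\chi_i(U_2C_r-C_rU_1)(k\eta_ie).
\]
The three terms on the right are estimated by the definition of $\gT$, by \eqref{far} and by \eqref{comm}, respectively. This gives
\[
\|\chi_iC_r(k\eta_ie)\|\lesssim(\gA+\gT)\,2^{-i}\|1_{I_i}e\|_{\sigma_1}.
\]
Since $\sum_i4^{-i}1_{I_i}\lesssim|k|^2$ on $\TT$,
\[
\sum_i\|\chi_iC_r(k\eta_ie)\|^2\lesssim(\gA+\gT)^2\|ke\|^2 .
\]
Together with \eqref{far}, this proves \eqref{ktest}. The corresponding estimate for $\mu=\infty$ is the testing condition with $I=\TT$. By symmetry, the same estimates hold for $C_r^*$.

{\it Step 3: passage to the limit.} By \eqref{Cr}, $\|U_2^nC_r-C_rU_1^n\|\le2|n|\,\|\Delta\|$ for $n\in\ZZ$. The vectors $C_re$ are bounded uniformly in $r$, and a rational function with no poles on $\TT$ has exponentially decaying Fourier coefficients. Hence $\sup_r\|C_rf\|<\infty$ for every $f\in\cD_1$. Likewise, $\sup_r\|C_r^*g\|<\infty$ for every $g\in\cD_2$.

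Let $Xf$ and $X'g$ be the weak limits of $C_rf$ and $C_r^*g$ along an ultrafilter that tends to $1$. By \eqref{Cr} and \eqref{ktest}, these maps satisfy the assumptions of Theorem~\ref{thm:stein} with $\tau\lesssim\gA+\gT$. Thus $X$ extends to a bounded solution of \eqref{stein} with $\|X\|\lesssim\gA+\gT$, and \eqref{CrX} completes the proof. \qed

\end{document}
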